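\documentclass[a4paper,12pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Cbar}{\overline{\mathcal{C}}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\Xp}{X^{\mathrm{perf}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\im}{Im}

\title[The nef threshold of orthogonal modular varieties]
{The nef threshold of orthogonal modular varieties and the canonical model
for the even unimodular lattice of signature (2,26)}
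\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $12\lambda-D$ is nef on the perfect cone compactification
of the stable modular variety of every even lattice of signature $(2,n)$
with $n\ge 3$, and that the constant $12$ is optimal.
This determines the canonical model for $n\ge 13$ in the absence of branching,
and also for the even unimodular lattice of signature $(2,26)$.
The proof combines a limit of Borcherds products
with inequalities for Gaussian sums.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be an even lattice of signature $(2,n)$ with $n\ge 3$,
and $\cD$ be the associated symmetric domain of type IV.
The \emph{stable orthogonal group} $\widetilde O^+(L)$ consists of the isometries
which preserve $\cD$ and act trivially on $L^\vee/L$.
For a subgroup $\Gamma\subset\widetilde O^+(L)$ of finite index,
set $X=\cD/\Gamma$.
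Moduli spaces of lattice polarized K3 surfaces are examples.
The $\Proj$ of the ring of modular forms
is the Satake--Baily--Borel compactification $X^*$,
and we write $\lambda$ for the ample $\bQ$-line bundle of weight one.

When $L$ is unimodular of signature $(2,10)$,
Hashimoto and Ueda \cite{HU} determined the ring of modular forms with characters,
building on work of Looijenga and Brieskorn.
Nagano and Ueda \cite{NU} treated the signature $(2,18)$.
Both papers rest on explicit equations of K3 surfaces,
which are not available for the next signature $(2,26)$ or for a general lattice.
In large dimension $X$ is of general type \cite{GHS1,GHS2,Ma1},
and the ring which governs its geometry is the canonical ring.
This consists of modular forms whose order of vanishing at the boundary
is proportional to the weight.
To identify its $\Proj$,
one has to know which combinations of $\lambda$ and the boundary are nef.

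For principally polarized abelian varieties of dimension $g$,
this problem was solved by Hulek \cite{Hu} for $g=2,3$
and by Shepherd-Barron \cite{SB} in general.
On the perfect cone compactification with boundary $D$,
the class $s\lambda-D$ is nef exactly when $s\ge 12$,
and this compactification is the canonical model for $g\ge 12$.
Bakker and Tsimerman \cite{BT} proved an ampleness result
of a similar kind for ball quotients.

Let $\Xp\to X^*$ be the perfect cone compactification of $X$
and $D$ be its boundary divisor in the orbifold sense
(see Section \ref{sc:toroidal}).
We prove that the threshold is again $12$,
whatever the dimension and the discriminant.

\begin{theorem}\label{th:main}
The class $12\lambda-D$ is nef on $\Xp$,
and $s\lambda-D$ is ample for every $s>12$.
If $L$ contains two orthogonal copies of the hyperbolic plane $U$
and $\Gamma=\widetilde O^+(L)$,
then $12\lambda-D$ is not ample and $s\lambda-D$ is not nef for $s<12$.
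\end{theorem}

The canonical class of $\Xp$ as an orbifold is $n\lambda-D$.
It is therefore ample for $n\ge 13$, and this bound is sharp.
This applies to the moduli of polarized K3 surfaces of every degree.
To pass to the underlying variety,
recall from \cite{Ma2} that $\Gamma$ has \emph{no irregular cusp}
if every unipotent element of $\pm\Gamma$ lies in $\Gamma$.
This holds if $-1\in\Gamma$ or if $\Gamma$ is neat.

\begin{corollary}\label{cr:free}
Assume that $n\ge 13$, that $\pm\Gamma$ contains no reflection,
and that $\Gamma$ has no irregular cusp.
Then $\Xp$ is the canonical model of $X$.
\end{corollary}

For a unimodular lattice one can take $\Gamma=SO^+(L)$,
so that $X^*$ is the $\Proj$ of the ring of modular forms with characters for $O^+(L)$.
Corollary \ref{cr:free} gives its canonical model for $n=18,26,34,\dots$.

For $n=26$ we can also treat the full orthogonal group.
Its one-dimensional cusps correspond to the $24$ even unimodular definite lattices
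of rank $24$, and the \emph{Leech cusp} is the one given by the Leech lattice.

\begin{corollary}\label{cr:leech}
Let $L$ be the even unimodular lattice of signature $(2,26)$ and $\Gamma=O^+(L)$.
The degree $m$ part of the canonical ring of $X$
is the space of modular forms of weight $14m$
vanishing to order at least $m$ at the Leech cusp.
The canonical model $Y$ has a birational morphism to $X^*$,
which is an isomorphism away from the closure of the Leech cusp
and has a unique exceptional prime divisor $E$.
One has $K_Y=14\lambda-E$,
and $s\lambda-E$ is nef if and only if $s\ge 12$.
\end{corollary}

The ampleness of $K_{X^*}$ for this lattice was observed by Maeda and Odaka \cite{MO}.
We do not obtain generators of the canonical ring,
and we do not decide whether $12\lambda-D$ is semi-ample.

Shepherd-Barron uses Weissauer's forms of slope close to $12$ \cite{We},
which are products of theta constants.
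We use instead Borcherds products whose multiplicities approach a Gaussian.
They give the bound $4\pi=12.56\ldots$ almost directly.
The remaining factor $\pi/3$ comes from the fact
that a hyperplane misses a definite part of the Gaussian mass of a unimodular lattice.

Section \ref{sc:toroidal} fixes the notation for toroidal compactifications.
Sections \ref{sc:gauss} and \ref{sc:borcherds} contain the two ingredients just mentioned.
We apply them to curves meeting $X$ in Section \ref{sc:interior},
and finish the proof of Theorem \ref{th:main} in Section \ref{sc:boundary}.
The corollaries are deduced in Section \ref{sc:canonical}.

\section{Toroidal compactifications and modular forms}\label{sc:toroidal}

Our reference for this section is \cite{AMRT}.
For a primitive isotropic vector $e\in L$,
the lattice $N_e=(e^\perp\cap L)/\bZ e$ has signature $(1,n-1)$, and
\[
 \cD\cong\{Z\in N_e\otimes\bC\mid \im Z\in\cC_e\}
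\]
for a component $\cC_e$ of the cone of positive vectors.
Write $\Cbar_e$ for its closure, and $y^2$ for $(y,y)$.
The translations $Z\mapsto Z+y$ in $\widetilde O^+(L)$
are the Eichler transvections $\exp(e\wedge y)$ with $y\in N_e$.
Those in $\Gamma$ form a sublattice $\Lambda_e\subset N_e$ of finite index.

A modular form $f\ne 0$ has a Fourier expansion
$\sum_{\ell\in\Cbar_e}a(\ell)\exp(2\pi i(\ell,Z))$.
For a rational vector $y\in\Cbar_e$, set
$\ord_y f=\min\{(\ell,y)\mid a(\ell)\ne 0\}$.
This is homogeneous of degree one in $y$, and
\begin{equation}\label{eq:super}
 \ord_y f\ge 0,\qquad \ord_{y+y'}f\ge\ord_y f+\ord_{y'}f.
\end{equation}

Let $\cA_e$ be sets of primitive vectors of $\Lambda_e$ lying in $\Cbar_e$,
and assume that the condition $y\in\cA_e$ depends only
on the $\Gamma$-orbit of $e\wedge y$.
Define a concave function on $\Cbar_e$ by
\begin{equation}\label{eq:phi}
 \varphi_\cA(y)=\sup\Big\{\sum a_i\ \Big|\
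 a_i\in\bQ_{\ge 0},\ x_i\in\cA_e,\ y-\sum a_ix_i\in\Cbar_e\Big\}.
\end{equation}
If $\ord_xf\ge b$ for all $x\in\cA_e$,
then $\ord_yf\ge b\,\varphi_\cA(y)$ by \eqref{eq:super}.
We call $\cA=(\cA_e)$ \emph{polyhedral}
if $\varphi_\cA$ is rational and linear on each cone
of some admissible collection of fans.
On the corresponding toroidal compactification $\Xbar$
one then has the $\bQ$-Cartier divisor $D_\cA$
given in the toric charts by $\sum_y\varphi_\cA(y)D_y$.
Here $y$ runs over the primitive generators of the rays,
and $D_y$ is the toric divisor of $y$.

The set of all primitive vectors is polyhedral.
The maximal domains of linearity of its function are the cones
over the facets of the convex hull of $\Lambda_e\cap\Cbar_e\setminus\{0\}$,
and they define the \emph{perfect cone compactification} $\Xp$.
In this case $D_\cA=\sum_yD_y$ is the boundary divisor $D$,
and $-D$ is ample over $X^*$ \cite[Chapters II and IV]{AMRT}.
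We will prove the following form of Theorem \ref{th:main}.

\begin{theorem}\label{th:nef}
If $\cA$ is polyhedral, then $12\lambda-D_\cA$ is nef on $\Xbar$.
\end{theorem}

Let $C\to\Xbar$ be a non-constant map from a smooth projective curve
whose image meets $X$.
We are free to replace $C$ by a finite cover,
so we may assume that it lifts to a neat level.
Let $p_1,\dots,p_r$ be the points mapping to the boundary.
In a local coordinate $t$ at $p_j$
and the tube realization at a suitable vector $e_j$, the map has the form
\[
 Z=\frac{\log t}{2\pi i}\,y_j+(\text{holomorphic}),\qquad
 y_j\in\Lambda_{e_j}\cap\Cbar_{e_j}.
\]
It follows that
\begin{equation}\label{eq:curve}
 D_\cA\cdot C=\sum_j\varphi_\cA(y_j),\qquad
 k\,\lambda\cdot C\ge\sum_j\ord_{y_j}f
\end{equation}
for every modular form $f$ of weight $k$ which does not vanish identically on $C$.
The inequality counts the zeros of a section of $\lambda^k$ on $C$.
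It therefore also holds for a modular form on a rational subdomain containing a lift of $C$,
provided that the form is holomorphic at the cusps and invariant under the monodromy of $C$.

\section{Gaussian sums}\label{sc:gauss}

For a definite lattice $T$, write $|x|^2=|(x,x)|$ for the norm. Set
\[
 \theta(T)=\sum_{x\in T}e^{-\pi|x|^2},\qquad
 \vartheta(\delta)=\sum_{k\in\bZ}e^{-\pi k^2/\delta},\qquad \vartheta(0)=1.
\]
The function $\vartheta$ is increasing, and
\begin{equation}\label{eq:values}
 \vartheta(1/2)<1.0038,\qquad \vartheta(\pi^2/18)<1.0066,\qquad \pi/3<1.0472.
\end{equation}
The first lemma is standard (cf.~\cite{Ba}).

\begin{lemma}\label{lm:coset}
If $T'\subset T$ has index $j$, then $\theta(T)\le j\,\theta(T')$.
If $w\in T^\vee$, then $\theta(T)\le\vartheta(|w|^2)\,\theta(T\cap w^\perp)$.
\end{lemma}

\begin{proof}
By Poisson summation, the Gaussian sum over a translate of a lattice
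is at most the sum over the lattice itself.
Apply this to the cosets of $T'$,
and to the layers $(x,w)=k$, which lie at distance $|k|/|w|$ from $w^\perp$.
\end{proof}

The second lemma uses Laguerre polynomials
as in the linear programming bounds of Cohn and Elkies \cite{CE}.

\begin{lemma}\label{lm:moment}
Let $K$ be a definite unimodular lattice and $T\subset K$ be a sublattice of smaller rank.
Then $\theta(K)\ge 1.086\,\theta(T)$.
\end{lemma}

\begin{proof}
Give $x\in K$ the probability $e^{-\pi|x|^2}/\theta(K)$.
Choose a real unit vector $v$ orthogonal to $T$,
and let $m_k$ be the $k$-th moment of $s=2\pi(x,v)^2$.
The Laguerre polynomials of parameter $-1/2$ and degrees $1$ and $3$ are
\[
 \frac12-s,\qquad \frac5{16}-\frac{15}8s+\frac54s^2-\frac16s^3.
\]
Their products with $e^{-\pi|x|^2}$ are eigenfunctions of the Fourier transform
with eigenvalue $-1$, so their sums over $K=K^\vee$ vanish.
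This gives $m_1=\frac12$ and $m_3=\frac{15}2m_2-\frac{15}4$.
The Cauchy--Schwarz inequality $m_2^2\le m_1m_3$
now implies $m_2\le(15+\sqrt{105})/8<3.156$.
By the Cauchy--Schwarz inequality again,
the probability that $s\ne 0$ is at least $m_1^2/m_2>0.0792$.
Hence $\theta(T)/\theta(K)<0.9208<1/1.086$.
\end{proof}

\section{A limit of Borcherds products}\label{sc:borcherds}

In this section $L$ is unimodular, so that $k_0=n/2+1$ is congruent to $2$ modulo $4$.
Every function on the upper half plane which transforms with weight $k_0$
under $SL_2(\bZ)$ therefore vanishes at $\tau=i$.
Write $\tau=u+iv$ and $q=e^{2\pi i\tau}$,
and let $\CT$ denote the constant term of a $q$-series.
Fix $e$ and omit it from the notation.
For a primitive isotropic vector $c\in N\cap\Cbar$,
the lattice $K_c=(c^\perp\cap N)/\bZ c$ is definite and unimodular of rank $n-2$.
Let $\Theta_c$ be its theta series.
For $y\in\cC$, set
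\[
 \Theta_y(\tau)=v^{1/2}\sum_{x\in N}q^{-x^2/2}e^{-2\pi v(x,y)^2/y^2},
\]
which transforms with weight $k_0-2$.

\begin{theorem}[{Borcherds \cite[Section 10 and Theorem 13.3]{Bo2}}]\label{th:borcherds}
Let $f=\sum_{k\ge 0}b_kq^{-k}+O(q)$ be a weakly holomorphic modular form
of weight $2-k_0$ for $SL_2(\bZ)$ with $b_k\in\bZ_{\ge 0}$.
There is a modular form $\Psi_f$ of weight $b_0/2$ for $O^+(L)$,
with a character of finite order,
whose divisor is $\frac12\sum_{x\in L,\,x^2<0}b_{-x^2/2}\,x^\perp$.
For $c$ as above and rational $y\in\cC$, one has
\begin{equation}\label{eq:weyl}
 \ord_c\Psi_f=\frac1{24}\CT(fE_2\Theta_c),\qquad
 \ord_y\Psi_f=\frac{\sqrt{y^2}}{8\sqrt2\,\pi}
 \int^{\mathrm{reg}}f\,\Theta_y\,\frac{du\,dv}{v^2}.
\end{equation}
\end{theorem}

Here $E_2=1-24q-\cdots$, and the integral is the limit as $R\to\infty$
of the integral over the part $v\le R$ of the standard fundamental domain.
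The orders in \eqref{eq:weyl} are the pairings with the Weyl vector
of a chamber whose closure contains $c$ or $y$.
We allow $b_k\in\bQ_{\ge 0}$, with the understanding that $\Psi_f$
is then a formal root of a modular form with trivial character.

Let $g_j=q^j+O(q^d)$, $0\le j<d$, be the echelon basis
of the holomorphic modular forms of weight $k_0$,
and let $a_j(k)\in\bZ$ be the coefficients of $g_j$.
By Serre duality, a finite sequence $(b_k)$ comes from a form $f$ if and only if
\begin{equation}\label{eq:duality}
 b_j=-\sum_{k\ge d}b_ka_j(k),\qquad 0\le j<d.
\end{equation}
The infinite sequence $b_k=e^{-2\pi k}$ satisfies \eqref{eq:duality} since $g_j(i)=0$.
Choose finitely supported sequences of rational numbers
$0\le b_k^{(\nu)}\le e^{-2\pi k}$, $k\ge d$,
converging termwise to $e^{-2\pi k}$ as $\nu\to\infty$,
and define the first $d$ terms by \eqref{eq:duality}.
Then $b_j^{(\nu)}\to e^{-2\pi j}$, so all terms are non-negative for large $\nu$.
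Let $f_\nu$ be the resulting forms, and $\Psi_\nu$ be their Borcherds products.
Dominated convergence gives
\begin{equation}\label{eq:limit}
 \lim_{\nu\to\infty}\CT(f_\nu G)=G(i)
\end{equation}
for every $G$ which is holomorphic on the disk $|q|<1$.

\begin{proposition}\label{pr:h}
The limit $h(y)=8\pi\lim_\nu\ord_y\Psi_\nu$ exists for every rational $y\in\Cbar$.
It is non-negative, homogeneous and superadditive.
If $c\in N\cap\Cbar$ is primitive isotropic and $y\in\cC$ is rational, then
\[
 h(c)=\theta(K_c),\qquad h(y)\ge\sqrt{2y^2}\;\theta(y^\perp\cap N).
\]
\end{proposition}

\begin{proof}
The formula for $h(c)$ follows from \eqref{eq:weyl}, \eqref{eq:limit} and $E_2(i)=3/\pi$.

For $y\in\cC$ we evaluate the integral by Stokes' theorem, as in \cite{Bo2,BF}.
The periodic function
\[
 G^-(\tau)=\sum_{x\in N}q^{-x^2/2}\int_v^\infty e^{-2\pi t(x,y)^2/y^2}\,t^{-3/2}\,dt
\]
satisfies $2iv^2\partial_{\bar\tau}G^-=\Theta_y$.
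Multiplying $G^-$ by a cut-off function equal to one near the cusp,
we obtain a smooth function of weight $k_0$
which solves this equation up to a compactly supported error.
The error can be removed by a function which is holomorphic at the cusp,
because the first cohomology of the line bundle of weight $k_0$
on the compact modular curve vanishes.
We thus find a solution $G=G^++G^-$ of weight $k_0$,
where $G^+$ is holomorphic on $|q|<1$.

Stokes' theorem shows that the integral in \eqref{eq:weyl} is the limit of
$-\int_0^1(fG)(u+iR)\,du$.
The contribution of $G^-$ tends to zero,
since the coefficients of $f$ grow subexponentially.
The integral is therefore $-\CT(fG^+)$.
For $f=f_\nu$ this converges to $-G^+(i)$,
which equals $G^-(i)$ because $G(i)=0$.
Every term of $G^-(i)$ is positive,
and the terms with $(x,y)=0$ add up to $2\,\theta(y^\perp\cap N)$.
This proves the existence of $h(y)$ and its lower bound.
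The other properties come from \eqref{eq:super}.
\end{proof}

\begin{corollary}\label{cr:h}
Let $c,x\in N\cap\Cbar$ be non-zero, with $c$ primitive isotropic.
Then $h(x)\ge\theta(K_c)/J$, where $J=\max\{1,(c,x)\}$.
\end{corollary}

\begin{proof}
If $(c,x)=0$, then $x$ is a positive integral multiple of $c$.
Otherwise $K'=c^\perp\cap x^\perp\cap N$ embeds in $K_c$ with index at most $J$,
so $\theta(K')\ge\theta(K_c)/J$ by Lemma \ref{lm:coset}.
Proposition \ref{pr:h} gives $h(x)\ge\theta(K')$,
both when $x^2=0$ and when $x^2\ge 2$.
\end{proof}

\section{Curves meeting the interior}\label{sc:interior}

\begin{proposition}\label{pr:interior}
If a curve $C$ in $\Xbar$ meets $X$, then $(12\lambda-D_\cA)\cdot C\ge 0$.
\end{proposition}

The proof occupies this section.
By \cite{Ni}, the lattice $L$ embeds primitively
in an even unimodular lattice of signature $(2,8m+2)$ for large $m$.
The group $\Gamma$ extends by the identity on the orthogonal complement.
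The bundle $\lambda$ is compatible with the embedding,
and the function \eqref{eq:phi} can only increase when more vectors $x_i$ are allowed.
By \eqref{eq:curve}, we may therefore assume that $L$ is unimodular and prove
\begin{equation}\label{eq:goal}
 12\,\lambda\cdot C\ge\sum_j\varphi(y_j),
\end{equation}
where $\varphi$ is defined by allowing all non-zero $x_i\in N_e\cap\Cbar_e$
in \eqref{eq:phi}.

Lift the universal cover of $C\setminus\{p_1,\dots,p_r\}$ to $\cD$,
and let $T\subset L$ be the lattice of vectors orthogonal to the whole image.
It is negative definite, of rank at most $n-1$.
After passing to a finite cover, the monodromy of $C$ fixes $T$ pointwise.
In particular $e_j$ and $y_j$ are orthogonal to $T$,
and $T$ embeds in $N_{e_j}$.

\begin{lemma}\label{lm:degree}
One has $4\pi\,\theta(T)\,\lambda\cdot C\ge\sum_jh(y_j)$.
\end{lemma}

\begin{proof}
We use the quasi-pullback of \cite{Bo1}.
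Divide $\Psi_\nu$ by the linear form $(x,\cdot)$ to the power $b^{(\nu)}_{|x|^2/2}$
for each pair $\pm x\in T\setminus\{0\}$,
and restrict the quotient to the subdomain of $T^\perp$.
The result is invariant under the monodromy and has weight
$\frac12\sum_{x\in T}b^{(\nu)}_{|x|^2/2}$, which converges to $\theta(T)/2$.
Its zeros lie on hyperplanes $x^\perp$ with $x\in L\setminus T$,
so it does not vanish identically on $C$.
It is the restriction of a derivative of $\Psi_\nu$ in the directions of $T$,
so its order at $y_j$ is at least $\ord_{y_j}\Psi_\nu$.
Apply \eqref{eq:curve} and let $\nu\to\infty$.
\end{proof}

To bound $\varphi$, we attach a vector $\ell\in\cC$ with $\ell^2=2$ to each $y\in N\cap\cC$.
Below, $x$ denotes any non-zero vector of $N\cap\Cbar$.
\begin{itemize}
\item[(a)]
Suppose that there is a primitive isotropic $c\in N\cap\Cbar$
such that $m=(y,c)$ satisfies $m^2<y^2/2$.
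Write $y=(y^2/2m)\,c+m\,c^*$, so that $c^*$ is isotropic and $(c,c^*)=1$,
and set $\ell=c+c^*$. Then
\[
 y=m\ell+tc\ \text{ with } t>0,\qquad
 (\ell,y)=2m+t=m+\frac{y^2}{2m},\qquad
 (\ell,x)\ge\max\{1,(c,x)\}.
\]
The last inequality holds because $(c,x)=0$ forces $x\in\bZ_{>0}\,c$.
\item[(b)]
Otherwise set $\ell=\sqrt{2/y^2}\,y$, so that $(\ell,y)=\sqrt{2y^2}$.
Then $(\ell,x)\ge 1$ for isotropic $x$ by assumption,
and $(\ell,x)\ge\sqrt{2x^2}\ge 2$ for the other $x$.
\end{itemize}
In both cases $\varphi(y)\le(\ell,y)$.
For isotropic $y$, one has $y=\varphi(y)\,c$ with $c$ primitive.

Call $C$ \emph{exceptional} if $T$ has a primitive sublattice $T_0$ of rank $n-2$
such that $T_0^\perp$ contains an isotropic plane
and $T_0^\vee$ has no non-zero vector of norm less than $1/2$.

\begin{lemma}\label{lm:exceptional}
If $C$ is exceptional, then \eqref{eq:goal} holds.
\end{lemma}

\begin{proof}
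The rational quadratic space spanned by $T_0^\perp$ is split of signature $(2,2)$,
so a maximal even overlattice of $T_0^\perp$ is isomorphic to $U\perp U$.
After a finite cover, the monodromy lies in the image of $SL_2(\bZ)\times SL_2(\bZ)$.
The Lorentzian lattice at a cusp of $U\perp U$ is $U$, with isotropic basis $c_1,c_2$.
The vector $y=y_j$ becomes $ac_1+bc_2$ with $a,b\in\bZ_{\ge 0}$ and $y^2=2ab$.
Since $e_j$ is a positive multiple of a primitive vector of $U\perp U$,
the form $\Delta(\tau_1)\Delta(\tau_2)$ of weight $12$ has order at least $a+b$ at $p_j$.
It has no zeros in the interior,
so by \eqref{eq:curve} it suffices to show that $\varphi(y)\le a+b$.

If $y$ is isotropic, then the primitive vector $y/\varphi(y)$ comes from $T_0^\perp$,
and the inequality follows.
In case (b) one has $\varphi(y)\le 2\sqrt{ab}\le a+b$.
In case (a), let $\delta$ be the norm of the projection of $c$ to $T_0^\vee$.
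The component of $c$ orthogonal to $T_0$ has square $\delta$,
so the reverse Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:delta}
 \delta\le(y,c)^2/y^2.
\end{equation}
This is less than $1/2$, so $\delta=0$ and $c$ comes from $T_0^\perp$.
We may assume that $c\in\bZ_{>0}\,c_1$.
Then $b\le m<\sqrt{ab}$, and hence $\varphi(y)\le m+ab/m\le a+b$.
\end{proof}

\begin{lemma}\label{lm:gain}
Suppose that $C$ is not exceptional.
Let $c\in N_{e_j}\cap\Cbar_{e_j}$ be primitive isotropic,
and $\delta$ be the norm of its projection to $T^\vee$. Then
\[
 \theta(K_c)\ge
 \begin{cases}
 1.077\,\theta(T)&\text{if }\delta\le 1/2,\\
 1.074\,\theta(T)&\text{if }\delta\le\pi^2/18.
 \end{cases}
\]
\end{lemma}

\begin{proof}
The lattice $T_0=T\cap c^\perp$ embeds in $K_c$,
and $\theta(T)\le\vartheta(\delta)\theta(T_0)$ by Lemma \ref{lm:coset}.
If its rank is less than $n-2$, set $T_1=T_0$.
Otherwise, note that $T_0^\perp$ contains the isotropic plane
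spanned by $e_j$ and a lift of $c$.
Since $C$ is not exceptional, there is $w\in T_0^\vee$ with $0<|w|^2<1/2$,
and we set $T_1=T_0\cap w^\perp$.
In either case Lemmas \ref{lm:coset} and \ref{lm:moment} give
\[
 \theta(K_c)\ge 1.086\,\theta(T_1)
 \ge\frac{1.086}{\vartheta(\delta)\,\vartheta(1/2)}\,\theta(T).
\]
The claim follows from \eqref{eq:values}.
\end{proof}

\begin{lemma}\label{lm:local}
If $C$ is not exceptional, then $h(y_j)\ge\frac\pi3\,\theta(T)\,\varphi(y_j)$ for every $j$.
\end{lemma}

\begin{proof}
Write $y=y_j$. If $y$ is isotropic,
this follows from Proposition \ref{pr:h} and Lemma \ref{lm:gain} with $\delta=0$.
Assume that $y^2>0$, and take $a_i$ and $x_i$ as in \eqref{eq:phi}.
We have to show that $H=h(y)/\theta(T)$ is at least $\frac\pi3\sum a_i$.
We do so by averaging two lower bounds.

In case (a), the bound \eqref{eq:delta} for $T$ gives $\delta<1/2$.
The lattice $T_0=T\cap c^\perp$ is orthogonal to $\ell$ and embeds in $K_c$.
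Proposition \ref{pr:h} and Lemma \ref{lm:coset} give
\[
 h(y)\ge m\,h(\ell)+t\,h(c)\ge(2m+t)\,\theta(T_0)\ge 0.996\,(\ell,y)\,\theta(T).
\]
On the other hand $h(y)\ge\sum a_ih(x_i)$,
which we estimate by Corollary \ref{cr:h} and Lemma \ref{lm:gain}.
With $J_i=\max\{1,(c,x_i)\}$, the two bounds read
\[
 H\ge 0.996\sum a_iJ_i,\qquad H\ge 1.077\sum a_i/J_i.
\]
Average them with weights $0.36$ and $0.64$.
The coefficient of $a_i$ is then at least $1.0478$ if $J_i=1$,
at least $1.06$ if $J_i=2$, and at least $1.07$ if $J_i\ge 3$.
All these numbers exceed $\pi/3$.

In case (b), Proposition \ref{pr:h} gives $H\ge(\ell,y)\ge\sum a_i(\ell,x_i)$.
Let $\kappa\ge 1$ be the minimum of $(\ell,x)$ over the non-zero $x\in N\cap\Cbar$.
If $\kappa\ge\pi/3$, there is nothing more to prove.
Otherwise the minimum is attained at a primitive isotropic vector $c$,
and \eqref{eq:delta} for $T$ gives $\delta\le\kappa^2/2<\pi^2/18$.
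Decomposing $c$ and $x$ along $\ell$ and $\ell^\perp$,
one finds $(c,x)\le(\ell,c)(\ell,x)=\kappa\,(\ell,x)$.
With $J_i$ as before, we obtain
\[
 H\ge\sum a_i\max\{\kappa,J_i/\kappa\},\qquad H\ge 1.074\sum a_i/J_i.
\]
Average these with weights $0.36\kappa$ and $1-0.36\kappa>0.623$.
If $J_i=1$, the coefficient of $a_i$ is $0.36\kappa^2+1.074(1-0.36\kappa)$.
This is increasing for $\kappa\ge 1$ and equals $1.04736$ at $\kappa=1$.
If $J_i=2$, the coefficient is at least $0.72+0.537\cdot 0.623>1.05$.
If $J_i\ge 3$, it is at least $1.08$.
Again all these numbers exceed $\pi/3$.
\end{proof}

Lemmas \ref{lm:degree} and \ref{lm:local} give \eqref{eq:goal}
for curves which are not exceptional.
Together with Lemma \ref{lm:exceptional}, this proves Proposition \ref{pr:interior}.

\section{Curves in the boundary}\label{sc:boundary}

We return to an arbitrary even lattice $L$.

\begin{proposition}\label{pr:boundary}
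If $C$ is a curve in $\Xbar\setminus X$, then $(12\lambda-D_\cA)\cdot C\ge 0$.
\end{proposition}

\begin{proof}
Suppose first that $C$ lies over a zero-dimensional cusp.
Then $\lambda\cdot C=0$, and a finite cover of $C$ lifts to a complete toric stratum.
Since $\varphi_\cA$ is concave, $-D_\cA$ is nef on this stratum.

Otherwise the generic point of $C$ lies in the divisor
over the one-dimensional cusp of a rational isotropic plane $F$.
The open part of this divisor is a finite quotient
of a family of abelian varieties over a modular curve.
For a primitive $e\in F\cap L$,
let $c\in\Cbar_e$ generate $(F\cap L)/\bZ e$,
and let $y_F$ be the primitive vector of $\Lambda_e$ on the ray of $c$.
The stabilizer $\Gamma_F$ acts on $F\cap L$ through $SL_2(\bZ)$.
Hence $\Delta(\tau)$ with $\tau=(c,Z)$ transforms with weight $12$ under $\Gamma_F$.
At every such $e$, its Fourier exponents are positive integral multiples of $c$.
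Note that $(c,x)\ge 1$ for all $x\in\cA_e$ other than $y_F$.

A function of weight $k$ for $\Gamma_F$ with order at least $b$ at every $x\in\cA_e$,
for all $e\in F$, defines a section of $k\lambda-bD_\cA$
on the normalization of the closure of our divisor.
If $y_F\notin\cA_e$, then $\varphi_\cA(y_F)=0$.
In this case $\Delta(\tau)$ is a section of $12\lambda-D_\cA$
which does not vanish at the generic point of $C$, and we are done.

Suppose that $y_F\in\cA_e$, so that $\varphi_\cA(y_F)=1$.
Take a Jacobi theta function of the definite lattice $(F^\perp\cap L)/(F\cap L)$,
with large index and a rational characteristic.
Its weight is $(n-2)/2$, independently of the index.
Because torsion points are dense in an abelian variety,
the theta functions of a fixed index and a sufficiently divisible level
have no common zero on the fiber through a chosen general point of $C$.
A general linear combination of them is non-zero
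at the finitely many points of the level cover above that point.
Its norm down to $\Gamma_F$, raised to a suitable power,
is a holomorphic Jacobi form $\phi$ which does not vanish identically on $C$.
Regard $\phi$ as a function on $\cD$ of weight $k$.
Its Fourier exponents $\ell$ lie in $\Cbar_e$ and satisfy $(\ell,y_F)=b$
for a fixed integer $b$, and the ratio $k/b$ can be made arbitrarily small.

The product $\phi\,\Delta(\tau)^b$ has order exactly $b$ at $y_F$,
and at least $b$ at every other $x\in\cA_e$.
It gives a section of $(k+12b)\lambda-bD_\cA$ which is non-zero on $C$.
Letting $k/b\to 0$ proves the claim.
\end{proof}

Theorem \ref{th:nef} follows from Propositions \ref{pr:interior} and \ref{pr:boundary}.

\begin{proof}[Proof of Theorem \ref{th:main}]
The class $12\lambda-D$ is nef by Theorem \ref{th:nef}.
Since $-D$ is ample over $X^*$, the class $s\lambda-D$ is ample for large $s$.
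By convexity it is ample for every $s>12$.

Suppose that $U\perp U\subset L$ and $\Gamma=\widetilde O^+(L)$.
The subdomain of $U\perp U$ is a product of two upper half planes,
on which $SL_2(\bZ)\times SL_2(\bZ)$ acts through $\Gamma$.
Fixing the second coordinate gives a map from the modular curve of level one to $\Xp$.
It has a single cusp, whose vector $y_1$ is primitive isotropic.
The form $\Delta$ has a simple zero there and no other zero,
so $12\,\lambda\cdot C=D\cdot C>0$ on this curve.
\end{proof}

\section{The canonical bundle and the canonical model}\label{sc:canonical}

Suppose that $n\ge 9$ and that $\Gamma$ has no irregular cusp.
Let $\Xbar$ be a projective toroidal compactification defined by smooth fans,
which can be chosen to refine any given admissible fans.
By \cite[Section 2]{GHS1}, as completed in \cite{Ma1,Ma2},
the variety $\Xbar$ has canonical singularities and
\begin{equation}\label{eq:K}
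 K_{\Xbar}=n\lambda-R-\sum_yD_y.
\end{equation}
Here $R$ is one half of the closure of the branch divisor.
Its pull-back to $\cD$ is the reduced union of the mirrors
of the reflections in $\pm\Gamma$.

\begin{proof}[Proof of Corollary \ref{cr:free}]
Take $\Xbar$ with a morphism $p\colon\Xbar\to\Xp$,
and let $\cA$ consist of all primitive vectors.
Since $R=0$, one has $K_{\Xp}=n\lambda-D$ and
\[
 K_{\Xbar}=p^*K_{\Xp}+\sum_y(\varphi_\cA(y)-1)D_y.
\]
All coefficients are non-negative, so $\Xp$ has canonical singularities.
Its canonical class is ample by Theorem \ref{th:main}.
\end{proof}

From now on $L$ is unimodular of signature $(2,26)$ and $\Gamma=O^+(L)$.
There is a single zero-dimensional cusp.
Let $W$ be the group generated by the reflections in the $(-2)$-vectors of $N$,
and let $\rho\in N\cap\Cbar$ be a primitive isotropic vector
such that $K_\rho$ is the Leech lattice.
Conway \cite{Co} showed that
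\[
 P=\{\ell\in\Cbar\mid(\ell,r)\ge 0
 \text{ for all }r\in N\text{ with }r^2=-2\text{ and }(\rho,r)=1\}
\]
is a chamber of $W$, and that its stabilizer fixes $\rho$.
Hence $W\rho$ is the set of all primitive isotropic vectors of Leech type in $\Cbar$.
The slice $(\ell,\rho)=1$ of $P$ is the epigraph of a convex piecewise linear function
whose domains of linearity are the Voronoi cells of the Leech lattice.
In particular, its vertices are rational with bounded denominators.

\begin{lemma}
The set $\cA=W\rho$ is polyhedral.
\end{lemma}

\begin{proof}
By convex duality, $\varphi_\cA(y)$ for $y\in\cC$ is the infimum of $(\ell,y)$
over those $\ell\in\Cbar$ which satisfy $(\ell,w\rho)\ge 1$ for all $w\in W$.
For $\ell\in P$ this condition reduces to $(\ell,\rho)\ge 1$.
The infimum can thus be taken over the $W$-translates of the vertices of the slice.
This formula remains true on rational isotropic rays.
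Indeed, both sides are $1$ at $\rho$,
and both vanish on any other such ray in $P$, since that ray passes through a vertex.

On the generators of a rational polyhedral cone in $\Cbar$,
these linear forms take non-negative values with bounded denominators.
By Dickson's lemma, finitely many of them compute the infimum on that cone.
Subdividing an admissible fan into domains of linearity
therefore gives an admissible fan.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:leech}]
Choose the fan of $\Xbar$ so that $\varphi_\cA$ is linear on its cones.
Borcherds \cite{Bo1} constructed a form $\Phi$ of weight $12$ and character $\det$
whose divisor on $\cD$ is the reduced union of the mirrors.
It has the expansion
\[
 \Phi(Z)=\sum_{w\in W}\det(w)\,\Delta\big((w\rho,Z)\big).
\]
Hence $\eta(y)=\ord_y\Phi$ equals $\min_w(w\rho,y)$.
For primitive $y$, this integer vanishes exactly when $y\in\cA$.
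If $y\notin\cA$ is primitive isotropic, then $\eta(y)\ge 2$,
because $(w\rho,y)=1$ would imply $K_y\cong K_\rho$.

By \eqref{eq:K}, an $m$-canonical form is a product $\Phi^mf$,
where $f$ is a modular form of weight $14m$ with trivial character
such that $m\eta(y)+\ord_yf\ge m$ for every ray.
This condition is empty unless $y\in\cA$.
This proves the description of the canonical ring.

Next, \eqref{eq:K} can be written as
\begin{equation}\label{eq:zariski}
 K_{\Xbar}=(14\lambda-D_\cA)+\sum_y\big(\eta(y)+\varphi_\cA(y)-1\big)D_y.
\end{equation}
The coefficient of $D_y$ in the sum is zero for $y\in\cA$ and positive for every other ray.
By \eqref{eq:super}, the canonical ring is the section ring of
$14\lambda-D_\cA=2\lambda+(12\lambda-D_\cA)$,
and this class is nef and big by Theorem \ref{th:nef}.
The ring is finitely generated \cite{BCHM},
so the class is semi-ample \cite[Theorem 2.3.15]{La}.
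It defines a birational morphism $\Xbar\to Y$ and is the pull-back of $K_Y$.
The sum in \eqref{eq:zariski} is consequently exceptional over $Y$.

A curve contracted by this morphism has degree zero
against both nef classes $\lambda$ and $12\lambda-D_\cA$.
Hence $\Xbar\to X^*$ factors through $Y$.
The divisor $D_\cA$ lies over the closure of the Leech cusp,
so $Y\to X^*$ is an isomorphism elsewhere.
The divisor over the Leech cusp is not contracted in $Y$,
because $-D_\cA$ is ample on its general fiber over $X^*$.
Its image $E$ is thus the only exceptional divisor of $Y\to X^*$,
and $K_Y=14\lambda-E$.

Finally, $E$ pulls back to $D_\cA$, so $12\lambda-E$ is nef.
Write $L$ as the orthogonal sum of $U\perp U$ and the negative of the Leech lattice.
The curve constructed at the end of Section \ref{sc:boundary}
then satisfies $12\,\lambda\cdot C=D_\cA\cdot C>0$,
so $s\lambda-E$ is not nef for $s<12$.
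\end{proof}

\end{document}
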